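\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\KK}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\JJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\N}{\nabla}
\newcommand{\del}{\partial}
\newcommand{\hook}{\mathbin{\lrcorner}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Entropy stable singularities of Yang-Mills flow}
\author{Claude}
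\date{Autonomous unpublished manuscript}

\begin{abstract}
Kelleher and Streets showed that a non-cylindrical Yang-Mills soliton which is $\FF$-unstable is entropy unstable. We prove the converse for nondegenerate solitons of bounded curvature, and we extend both directions to cylinders, the converse under one explicit integral condition. We then show that the Gastel shrinkers are $\FF$-stable and nondegenerate, without any symmetry assumption, in their whole range $5\le n\le 9$. The case $n=5$ was known. It follows that nonflat entropy stable solitons exist in every dimension $n\ge5$, and that on every closed manifold of dimension $5\le n\le 9$ an open set of connections develops a Gastel singularity.
\end{abstract}

\maketitle

\section{Introduction}

Colding and Minicozzi \cite{CM} identified the generic singularities of mean curvature flow by asking which shrinkers locally minimize an entropy. Kelleher and Streets \cite{KS}, and independently Chen and Zhang \cite{CZ}, began the corresponding program for Yang-Mills flow. Over closed manifolds of dimension at most four this flow is smooth for all time \cite{Rade,Waldron}. In higher dimensions it can become singular \cite{Naito,Gastel}. Its type I singularities are modelled on \emph{solitons} \cite{Weinkove}, which are connections $A$ over $\R^n$ with $D^*F+\frac x2\hook F=0$.

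The relevant functionals come from Hamilton's monotonicity formula \cite{Hamilton}:
\[
\FF_{x_0,t_0}(A)=t_0^2\int_{\R^n}|F_A|^2G_{x_0,t_0},\qquad
G_{x_0,t_0}=(4\pi t_0)^{-\frac n2}e^{-\frac{|x-x_0|^2}{4t_0}},\qquad
\lambda(A)=\sup_{x_0,t_0}\FF_{x_0,t_0}(A).
\]
As in \cite{CZ}, a soliton is \emph{entropy stable} if it minimizes the entropy $\lambda$ among connections uniformly $C^1$-close to it. It is \emph{$\FF$-unstable} if some compactly supported variation makes the second variation of $\FF$ negative, however the base point $(x_0,t_0)$ is varied. It is \emph{cylindrical} if $V\hook F\equiv0$ for a constant vector $V\ne0$. The main theorem of \cite{KS} says that a non-cylindrical, $\FF$-unstable soliton with polynomial curvature growth is entropy unstable. This leaves open the converse, the case of cylinders, and whether any nonflat soliton is entropy stable at all.

Up to gauge and rotation, a nonflat soliton is the pullback to $\R^n=\R^d_z\times\R^k_y$ of a non-cylindrical soliton $A'$ on $\R^d$, which we call its \emph{core}. We say that $A'$ is \emph{nondegenerate} if its only Jacobi fields come from rotations and gauge transformations (Definition \ref{nondeg}). Set
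\begin{equation}\label{kappa}
\kappa(A')=\int_{\R^d}\Big(3-\frac d2+\frac{|z|^2}4\Big)|z\hook F_{A'}|^2\,G_{0,1}.
\end{equation}
This is automatically positive when $d\le6$.

\begin{thm}\label{main}
Let $A$ be a nonflat soliton on $\R^d\times\R^k$ with core $A'$ and finite entropy.
\begin{enumerate}
\item If $A'$ is $\FF$-unstable, there is a one-form $B$, pulled back from a compactly supported form on $\R^d$, such that $\lambda(A+sB)<\lambda(A)$ for all small $s\ne0$.
\item Suppose $A'$ has bounded curvature and is $\FF$-stable and nondegenerate. If $k\ge1$, suppose also that $\kappa(A')\neq0$. Then $A$ is entropy stable. More precisely, there are $R,\epsilon>0$ such that
\[
\|\tilde A-A\|_{C^1(B^d_R\times\R^k)}\le\epsilon\quad\Longrightarrow\quad\lambda(\tilde A)\ge\lambda(A).
\]
When $k=0$, closeness in $C^0(B_R)$ suffices, and equality holds only if $\tilde A$ differs from $A$ by a gauge transformation and a similarity of $\R^n$.
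\end{enumerate}
\end{thm}

Part (1) is the theorem of \cite{KS} with the pointwise growth hypothesis removed and with cylinders handled as in \cite{CM}. The substance is in part (2), which assumes nothing about $\tilde A$ outside a fixed ball or tube. Cylinders are always $\FF$-unstable, so their entropy stability cannot be read from the second variation. It is decided by a cubic term with coefficient $\kappa$.

For $5\le n\le9$ Gastel \cite{Gastel} constructed $SO(n)$-equivariant solitons with structure group $SO(n)$. By the \emph{Gastel shrinker} we mean the explicit one given in \cite{Weinkove} and studied in \cite[\S6]{KS}. Its stability under equivariant perturbations is due to Donninger--Sch\"orkhuber \cite{DS} for $n=5$ and to Glogi\'c--Sch\"orkhuber \cite{GS} for $5\le n\le9$. Without symmetry, Kim and Lee \cite{KL} proved stability up to finite codimension. Greilhuber and Wallauch \cite{GW} recently found the nonpositive spectrum for $n=5$, with the help of computer algebra. We treat all five dimensions at once, by hand. The operator $\LL$ below is the gauge-fixed second variation \eqref{LL}.

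\begin{thm}\label{gastel}
For $5\le n\le9$, the nonpositive spectrum of $\LL$ at the Gastel shrinker consists of $-1$, with multiplicity one, and $-\frac12$, with multiplicity $n$. Thus the Gastel shrinker is $\FF$-stable and nondegenerate. Moreover $\kappa>0$.
\end{thm}

Solitons of finite entropy in dimension $n\le4$ are flat \cite{KS,CZ}, so the two theorems give the following.

\begin{cor}
The product of a Gastel shrinker with any $\R^k$ is entropy stable. Hence nonflat entropy stable solitons of finite entropy exist on $\R^n$ exactly when $n\ge5$.
\end{cor}

The point of entropy stability is that such singularities should survive perturbation of the initial data. For the Gastel shrinkers we can prove this.

\begin{thm}\label{generic}
Let $5\le n\le9$, and fix an $SO(n)$-bundle over a closed Riemannian $n$-manifold. There is a nonempty $C^1$-open set of connections whose Yang-Mills flows develop a type I singularity at a finite time $T$. For each of these flows there is a point at which the rescalings by $\sqrt{T-t}$ converge to the Gastel shrinker as $t\to T$, smoothly on compact sets, up to gauge and rotation.
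\end{thm}

Variational and dynamical stability statements of a similar kind were recently obtained for a Ricci shrinker by Kim and Ozuch \cite{KO}. Third order terms along cylinders play a related role in \cite{CIM}, and a coefficient analogous to $\kappa$ appears for the semilinear heat equation in \cite{MRS}.

Several questions remain. Theorem \ref{main} does not decide the degenerate case or the case $\kappa=0$, and we do not prove an analogue of Theorem \ref{generic} for $n\ge10$. Nor do we classify stable shrinkers. Remark \ref{group} shows that any classification must depend on the structure group.

The paper is arranged as follows. In \S\ref{s2} we collect the facts we need about $\FF$ and its second variation. In \S\ref{s3} we prove a nonlinear lower bound for $\FF$ near any soliton of bounded curvature, and in \S\ref{s4} we deduce Theorem \ref{main}. Theorem \ref{gastel} is proved in \S\ref{s5}, which depends only on \S\ref{s2}. Theorem \ref{generic} is proved in \S\ref{s6}.

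\section{$\FF$-functional and entropy}\label{s2}

\subsection{Background}
The structure group is compact, and its Lie algebra $\fg$ carries an invariant inner product. Connections are smooth, and $|F|^2=\sum_{i<j}|F_{ij}|^2$. We write $G=G_{0,1}$ and use $\|\cdot\|$ for the norm of $L^2(G)$. The adjoint of $D$ in this space is $D^\dagger=D^*+\frac x2\hook$. We put
\[
H=x\hook F,\qquad S_{x_0,t_0}(A)=D^*F+\frac{x-x_0}{2t_0}\hook F,
\]
and call $A$ a soliton \emph{centered at} $(x_0,t_0)$ if $S_{x_0,t_0}(A)=0$. The default center is $(0,1)$. For a similarity $\gamma(x)=V+\varrho Ox$ we have $\FF_{\gamma^{-1}(0),\varrho^{-2}}(\gamma^*A)=\FF_{0,1}(A)$. Pulling back to $\R^n\times\R^k$ does not change $\lambda$.

If $\tilde A=A+B$ and $E=F_{\tilde A}-F_A=DB+B\wedge B$, then
\begin{equation}\label{expand}
|F_{\tilde A}|^2-|F_A|^2=2\ip{F_A,DB}+|E|^2+2\ip{F_A,B\wedge B}.
\end{equation}

\begin{lemma}
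For a locally Lipschitz function $u$ on $\R^n$,
\begin{equation}\label{trace}
R\int_{\del B_R}u^2G+\frac14\int_{B_R}|x|^2u^2G\le\int_{B_R}(nu^2+4|\N u|^2)G.
\end{equation}
If $R\ge4$, and $W>0$ satisfies $W'\le-rW/4$ on $[R,\infty)$, then for locally Lipschitz $u(r)$,
\begin{equation}\label{hardy}
\int_R^\infty r^2u^2W\le16R\,u(R)^2W(R)+128\int_R^\infty u'^2W.
\end{equation}
\end{lemma}
\begin{proof}
For \eqref{trace}, integrate $\operatorname{div}(u^2Gx)$ and use $2|x||u||\N u|\le\frac14|x|^2u^2+4|\N u|^2$. For \eqref{hardy}, integrate $(ru^2W)'\le(1-\frac{r^2}8)u^2W+8u'^2W$ over $[R,R']$ and let $R'\to\infty$.
\end{proof}

\subsection{Entropy of shrinkers}
Finite entropy and bounded curvature each imply that $\int_{B_r}|F|^2$ grows polynomially. The next lemma is essentially contained in \cite{KS,CZ} and follows \cite{CM}.

\begin{lemma}\label{basepoint}
Let $A$ be a nonflat soliton with polynomial energy growth, and put $Z=(t_0-1)x+x_0$. The derivatives of $\FF_{x_0,t_0}(A)$ in the base point are
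\begin{equation}\label{dF}
\del_V\FF=-t_0\int\ip{Z\hook F,V\hook F}G_{x_0,t_0},\qquad
\del_{t_0}\FF=-\frac12\int\ip{Z\hook F,(x-x_0)\hook F}G_{x_0,t_0}.
\end{equation}
Moreover $n\ge5$ and $\lambda(A)=\FF_{0,1}(A)$, and the Hessian at $(0,1)$ is $(V,q)\mapsto-\|V\hook F\|^2-\frac12q^2\|H\|^2$. If $A$ is not cylindrical, this Hessian is negative definite, and the supremum of $\FF_{x_0,t_0}(A)$ outside any neighborhood of $(0,1)$ is less than $\lambda(A)$.
\end{lemma}
\begin{proof}
By the Bianchi identity and the soliton equation, $T_{ij}=\ip{e_i\hook F,e_j\hook F}-\frac12|F|^2\delta_{ij}$ satisfies $\del_iT_{ij}=\frac12\ip{H,e_j\hook F}$. Integrating $\del_i(T_{ij}X_jG_{x_0,t_0})$ with $X=V$ and with $X=x-x_0$ gives \eqref{dF}. At $(0,1)$ the second formula reads $\int(2-\frac n2+\frac{|x|^2}4)|F|^2G=0$, so $n\ge5$.

The two expressions for the mixed derivative at $(0,1)$ obtained from \eqref{dF} differ by a factor of two, so it vanishes. This gives the Hessian. We have $H\not\equiv0$, since otherwise $A$ vanishes in radial gauge. Finally \eqref{dF} gives
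\[
\frac d{ds}\FF_{sV,1+as^2}(A)=-s\int|(asx+V)\hook F|^2G_{sV,1+as^2}\le0\qquad(s\ge0).
\]
These paths reach every base point, and each crosses the boundary of a given small ball about $(0,1)$. The remaining claims follow.
\end{proof}

\subsection{Second variation operator}
Let $A$ be a soliton with bounded curvature. The local derivative estimates for the flow \cite{Weinkove} show that $\N F$ is bounded, and hence so is $H=-2D^*F$. By \eqref{expand}, half the second variation of $\FF_{0,1}$ is
\[
Q(B)=\int\big(|DB|^2+2\ip{F,B\wedge B}\big)G.
\]
Its operator is $L=D^\dagger D+\mathcal R$, where $(\mathcal RB)_j=[F_{ij},B_i]$. Gauge invariance gives $LD\xi=0$ and $D^\dagger L=0$. The Bochner formula reads
\begin{equation}\label{LL}
\LL:=L+DD^\dagger=\N^\dagger\N+\tfrac12+2\mathcal R.
\end{equation}
By \eqref{trace}, the form domain $H^1(G)$ embeds compactly in $L^2(G)$, so $\LL$ has discrete spectrum. Let $\NN$ be the sum of its eigenspaces with nonpositive eigenvalue.

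If $\LL\varphi=\mu\varphi$ with $\mu\le0$, then $u=D^\dagger\varphi\in L^2(G)$ solves $D^\dagger Du=\mu u$. Hence $Du=0$, and $\|u\|^2=\int\ip{\varphi,Du}G=0$. So $D^\dagger=0$ and $Q\le0$ on $\NN$. Furthermore,
\begin{equation}\label{nogauge}
\text{if $\varphi\in\NN$ and $\varphi=D\xi$ on $\R^n\setminus\{0\}$, then $\varphi=0$.}
\end{equation}
Indeed, $\xi$ is bounded near $0$ and lies in $L^2(G)$ by \eqref{trace}, so $\|\varphi\|^2=\int\ip{\xi,D^\dagger\varphi}G=0$.

We use two facts from \cite[\S4]{KS} and \cite[\S5]{CZ}. First, $H$ and $V\hook F$ are eigenforms with eigenvalues $-1$ and $-\frac12$. Second, $A$ is $\FF$-stable if and only if they span the negative eigenspaces.

\begin{defn}\label{nondeg}
$A$ is \emph{nondegenerate} if every element of $\ker\LL$ has the form $(\Omega x)\hook F+D\xi$ with $\Omega\in\mathfrak{so}(n)$ and $\xi$ smooth.
\end{defn}

\section{Variational properties}\label{s3}

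We use Coulomb gauge inside a large ball and radial gauge outside it. In the outer region the radial part of $E$ is linear in $B$, and the Gaussian weight makes it dominate the indefinite term in \eqref{expand}. For this reason no smallness is needed there.

\begin{prop}\label{local}
Let $A$ be a soliton with bounded curvature. Let $A_\omega$ be a finite-dimensional family of connections, smooth in $(\omega,x)$, with $A_0=A$ and $|F_{A_\omega}|\le K(1+|x|)$. Suppose every element of $\NN$ is tangent to the family at $\omega=0$, up to a term $D\xi$. Then there is $c>0$ such that for every large $R$ there are $\epsilon_R,C_R>0$ with the following property.

If $\sup_{B_R}|\tilde A-A|\le\epsilon\le\epsilon_R$, then after a gauge transformation $\tilde A=A_\omega+B$, where $|\omega|\le C_R\epsilon$ and $B$ is orthogonal to $\NN$ in $L^2(B_R,G)$. For $|x_1|+|t_1-1|\le\epsilon_R$, put
\[
G_1=G_{x_1,t_1},\qquad N^2=\int_{B_R}(|\N B|^2+|B|^2)G+\int_{\R^n}|B|^2G_1.
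\]
Then:
\begin{enumerate}
\item $\FF_{x_1,t_1}(\tilde A)\ge\FF_{x_1,t_1}(A_\omega)+cN^2-c^{-1}\int|S_{x_1,t_1}(A_\omega)|^2G_1$.
\item If $\tilde A$ is a soliton centered at $(x_1,t_1)$ with $|F_{\tilde A}|\le K$, then $\FF_{x_1,t_1}(\tilde A)\le\FF_{x_1,t_1}(A_\omega)$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: the gauge.} Let $\mathcal T=\{D\xi+\varphi:\xi\in W^{1,2n}(B_R),\ \varphi\in\NN\}$. By the $L^p$ theory of the Neumann problem, the $L^2(B_R,G)$-orthogonal projection $\Pi$ onto the closure of $\mathcal T$ maps $L^{2n}(B_R)$ boundedly onto $\mathcal T$. The map
\[
(\xi,\omega,\tilde A)\mapsto\Pi\big((e^\xi)^*\tilde A-A_\omega\big)
\]
is smooth for $\xi\in W^{1,2n}$ and $\tilde A\in L^{2n}$. At $(0,0,A)$ its differential in $(\xi,\omega)$ is onto $\mathcal T$ and has finite-dimensional kernel. The implicit function theorem gives $g=e^\xi$ and $\omega$ such that $B=g^*\tilde A-A_\omega$ satisfies $\Pi B=0$ and $|\omega|+\|B\|_{L^{2n}(B_R)}\le C_R\epsilon$.

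In particular $D^\dagger B=0$ in $B_R$ and $B(\del_r)=0$ on $\del B_R$. This is a semilinear Neumann problem for $g\in W^{1,2n}$, so $g$ is smooth on $\overline{B_R}$. Extend $g$ by solving the ordinary differential equation $B(\del_r)=0$ along the rays $r\ge R$. Then $B$ is continuous and piecewise smooth on $\R^n$. Put
\[
E=F_{\tilde A}-F_{A_\omega},\qquad I=\int_{B_R}(|\N B|^2+|B|^2)G,\qquad I'=\int_{|x|>R}|E|^2G_1.
\]
We may assume $I'<\infty$, since otherwise $\FF_{x_1,t_1}(\tilde A)=\infty$. Let $\Phi=F_{A_\omega}$ in case (1), and $\Phi=F_{\tilde A}$ in case (2).

\textbf{Step 2: the interior.} The Bochner formula on $B_R$ has boundary term $R^{-1}\int_{\del B_R}|B|^2G\ge0$. Therefore
\[
\int_{B_R}\big(|DB|^2+2\ip{F,B\wedge B}\big)G\ge Q_R(B):=\int_{B_R}\big(|\N B|^2+\tfrac12|B|^2+2\ip{\mathcal RB,B}\big)G.
\]
We claim that $Q_R(B)\ge c_0I$ for all large $R$ and all $B$ orthogonal to $\NN$ on $B_R$, with $c_0\in(0,1)$ independent of $R$. If not, take $R_i\to\infty$ and such forms $B_i$ with $I=1$ and $\limsup Q_{R_i}(B_i)\le0$. By \eqref{trace} and Rellich's theorem, a subsequence, extended by zero, converges in $L^2(G)$ to some $B_\infty\in H^1(G)$. The limit is orthogonal to $\NN$ and the quadratic form of $\LL$ is nonpositive on it, so $B_\infty=0$. But then $Q_{R_i}(B_i)\to1$, a contradiction.

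The H\"older and Sobolev inequalities give
\[
\|B\wedge B\|_{L^2(B_R)}+\|E-DB\|_{L^2(B_R)}\le C_R\epsilon I^{1/2}.
\]
Also $G_1/G=1+O_R(\epsilon_R)$ on $B_R$. For $\epsilon_R$ small and either choice of $\Phi$, we conclude that
\[
\int_{B_R}\big(|E|^2+2\ip{\Phi,B\wedge B}\big)G_1\ge\tfrac34c_0I.
\]

\textbf{Step 3: the exterior.} For $r\ge R$ we have $B(\del_r)=0$, and so $\del_r\hook E=r^{-1}\N^{A_\omega}_{\del_r}(rB)$. Thus $u=r|B|$ satisfies $|\del_ru|\le r|E|$. Apply \eqref{hardy} on each ray with $W=r^{n-3}G_1$, and bound the boundary term by \eqref{trace}. This yields
\[
\int_{|x|>R}|x|^2|B|^2G_1\le C(I+I'),\qquad\text{hence}\qquad\int_{|x|>R}|\Phi||B|^2G_1\le\frac{CK}R(I+I'),
\]
with $C$ independent of $R$. For large $R$, Steps 2 and 3 together give
\begin{equation}\label{coercive}
\int_{\R^n}\big(|E|^2+2\ip{\Phi,B\wedge B}\big)G_1\ge\tfrac12c_0(I+I')\ge c_1N^2,
\end{equation}
with $c_1$ independent of $R$.

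\textbf{Step 4: conclusion.} For (1), integrate \eqref{expand} at $A_\omega$ against $G_1$. The bounds of Step 3 justify integrating the linear term by parts, and it becomes $2\int\ip{S_{x_1,t_1}(A_\omega),B}G_1$. Now use \eqref{coercive} and Young's inequality. For (2), use \eqref{expand} at $\tilde A$ with increment $-B$. The linear term integrates to zero, and \eqref{coercive} applies again.
\end{proof}

\section{Entropy stability}\label{s4}

\subsection{Unstable cores}
\begin{proof}[Proof of Theorem \ref{main}(1)]
Since pullback preserves entropy, we may take $k=0$. Let $B$ be a compactly supported unstable variation, and let $\Xi(x_0,t_0,s)=\FF_{x_0,t_0}(A+sB)$. The point $(0,1,0)$ is critical. The Hessian there is negative on vectors with nonzero $s$-component by hypothesis, and on the other nonzero vectors by Lemma \ref{basepoint}. So $(0,1,0)$ is a strict maximum of $\Xi$ on some $U\times[-s_0,s_0]$, with $U$ a closed ball about $(0,1)$.

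Outside $U$, Lemma \ref{basepoint} gives $\Xi(\cdot,\cdot,0)\le\lambda(A)-\delta$ for some $\delta>0$. The function $|F_{A+sB}|^2-|F_A|^2$ is $O(s)$ and has fixed compact support. Since $n\ge5$, at every base point we have
\[
|\Xi(x_0,t_0,s)-\Xi(x_0,t_0,0)|\le C|s|\,t_0^2\min(1,t_0^{-n/2})\le C|s|.
\]
Hence $\sup\Xi(\cdot,\cdot,s)<\lambda(A)$ for small $s\ne0$.
\end{proof}

\subsection{Stable solitons which are not cylindrical}
The case $k=0$ of Theorem \ref{main}(2) follows from alternative (a) below. Alternative (b) is used in \S\ref{s6}.

\begin{prop}\label{rigid}
Let $A$ be a non-cylindrical, $\FF$-stable, nondegenerate soliton with bounded curvature, and let $K=\sup|F_A|+1$. There are $R,\epsilon_1,C$ with the following property. Suppose $\sup_{B_R}|\tilde A-A|\le\epsilon\le\epsilon_1$, and that either
\begin{enumerate}
\item[(a)] $\FF_{x_1,t_1}(\tilde A)\le\lambda(A)$ whenever $|x_1|+|t_1-1|\le\frac12$, or
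\item[(b)] $\tilde A$ is a soliton centered within $\epsilon_1$ of $(0,1)$, and $|F_{\tilde A}|\le K$.
\end{enumerate}
Then $\tilde A$ is gauge equivalent to $\gamma^*A$ for a similarity $\gamma$ within $C\epsilon$ of the identity.
\end{prop}
\begin{proof}
Take the family $A_\omega=\gamma^*A$, with $\gamma$ a similarity near the identity. Its tangent vectors are $X\hook F+D(A(X))$ with $X=V+qx+\Omega x$, so Proposition \ref{local} applies. In case (a), let $(x_1,t_1)$ be the center of the soliton $\gamma^*A$. Then part (1) of that proposition gives $\lambda(A)\ge\lambda(A)+cN^2$, so $B=0$. In case (b), part (2) and Lemma \ref{basepoint} give $\lambda(\tilde A)\le\lambda(\gamma^*A)=\lambda(A)$, so (a) holds.
\end{proof}

\subsection{Cylinders}
Now let $k\ge1$, and let $A'$ be as in Theorem \ref{main}(2), written in radial gauge. Here $H=z\hook F$. On $dz$-components, $\LL$ is the sum of the operator of the core and $-\Delta_y+\frac y2\cdot\N_y$. On $dy$-components it is at least $\frac12$. So $\NN$ is spanned by the kernel of the operator of the core, together with
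\[
H,\qquad V\hook F,\qquad y_\alpha V\hook F,\qquad y_\alpha H,\qquad(y_\alpha y_\beta-2\delta_{\alpha\beta})H\qquad(V\in\R^d).
\]
All but the last two kinds come from similarities of $\R^n$. The form $y_\alpha H$ has eigenvalue $-\frac12$, which is why cylinders are $\FF$-unstable.

To realize the last two kinds we let the scale of the core depend on $y$. For small $p\in\R^k$ and a small symmetric matrix $h$, set
\[
P=p\cdot y+h_{\alpha\beta}(y_\alpha y_\beta-2\delta_{\alpha\beta}),\qquad\sigma=\sin P,\qquad\pi(z,y)=e^{-\sigma(y)/2}z,\qquad A^{p,h}=\pi^*A'.
\]
The derivative of this family at $(0,0)$ in the direction $(p,h)$ is $-\frac12PH$.

\begin{lemma}\label{neck}
We have $|F_{A^{p,h}}|\le C(1+|x|)$ and $\|S_{0,1}(A^{p,h})\|\le C(|p|+|h|^2)$. Moreover
\[
\FF_{0,1}(A^{p,h})=\lambda(A)+\tfrac83\kappa\tr h^3+O(|p|^2+|h|^4).
\]
\end{lemma}
\begin{proof}
The nonzero curvature components are $e^{-\sigma}F_{ij}\circ\pi$ and $-\frac12\sigma_\alpha e^{-\sigma/2}H_j\circ\pi$. This gives the first bound, as $H$ is bounded. By the soliton equation for $A'$, the form $S_{0,1}(A^{p,h})$ has no $dy$-components, and its $dz$-components are
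\[
\tfrac12e^{-\sigma/2}\Big[\big(1-e^{-\sigma}+\Delta\sigma-\tfrac y2\cdot\N\sigma\big)H_j-\tfrac12|\N\sigma|^2\big(H_j+z_i\N_iH_j\big)\Big],
\]
where $H_j$ and $z_i\N_iH_j$ are evaluated at $\pi(z,y)$. Since $P+\Delta P-\frac y2\cdot\N P=\frac12p\cdot y$, the second bound follows.

Let $\mathbb E$ denote the Gaussian integral in $y$. Then
\[
\FF_{0,1}(A^{p,h})=\mathbb E\big[\phi(\sigma)+\tfrac14J(\sigma)|\N\sigma|^2\big],\quad
\phi(\sigma)=\FF_{0,e^{-\sigma}}(A'),\quad J(\sigma)=e^{-\sigma}\!\int_{\R^d}|H|^2G_{0,e^{-\sigma}}.
\]
By \eqref{dF}, $\phi'=\frac12(e^{-\sigma}-1)J$. Write $J_0=J(0)=\|H\|^2$ and $J_1=J'(0)$, so that $2J_0-J_1=\kappa$. Up to $O(|p|^4+|h|^4)$,
\[
\FF_{0,1}(A^{p,h})-\lambda(A)=\mathbb E\Big[\tfrac14J_0(|\N P|^2-P^2)+\tfrac1{12}(J_0-2J_1)P^3+\tfrac14J_1P|\N P|^2\Big].
\]
The quadratic part equals $-\frac14J_0|p|^2$. Cubic terms involving $p$ are $O(|p|^2+|h|^4)$. When $p=0$ we have $\mathbb E[P|\N P|^2]=\frac12\mathbb EP^3$ and $\mathbb EP^3=64\tr h^3$, so the cubic part is $\frac1{24}\kappa\cdot64\tr h^3$.
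\end{proof}

It remains to find a point on the axis where $p$ is negligible and $h$ has the sign of $\kappa$. We do so by maximizing a gauge invariant and rotation invariant average of the energy density.

\begin{proof}[Proof of Theorem \ref{main}(2) for $k\ge1$]
We may assume $\lambda(\tilde A)\le\lambda(A)$. Below, $c$ and $C$ are independent of $R$. We choose a small $\delta>0$, then $R$ large, then $\epsilon$ small. We assume $\tilde A$ is $\epsilon$-close to $A$ on the tube of radius $R+1$.

\textbf{Step 1: the test function.} Let $W_\infty=(1-\mu|x|^2)G$, where $\mu$ is a fixed small number with the sign of $\kappa$. The convolution $W_\infty*|F_A|^2$ is a linear combination of $\FF_{x_0,1}(A)$ and $\del_{t_0}\FF_{x_0,1}(A)$. It is independent of $y$, and by Lemma \ref{basepoint} it has a nondegenerate local maximum at $z=0$.

Cut $W_\infty$ off radially between the radii $R-1$ and $R$. The cutoff disturbs the finitely many linear conditions $\N(W*|F_A|^2)(0)=0$ by $o(1)$ as $R\to\infty$. We restore them by adding $o(1)$ multiples of finitely many fixed radial functions of compact support. Call the result $W$, and put $\Psi_{\tilde A}=W*|F_{\tilde A}|^2$. For large $R$, the function $\Psi_A$ still has a nondegenerate local maximum at $z=0$.

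At $A$, the first variation of $\Psi(x_0)$ in the direction $B$ is
\[
-2\int\big\langle\N\big(W(\cdot-x_0)/G\big)\hook F,B\big\rangle G.
\]
For $W_\infty$ and $x_0=(0,y_0)$ this equals $4\mu\int\ip{H,B}G_{x_0,1}$. So, as $R\to\infty$, the forms representing the first variations of $\del_{y_\alpha}\Psi(0)$ and $\del_{y_\alpha}\del_{y_\beta}\Psi(0)$ converge in $L^2(G)$ to
\begin{equation}\label{tests}
2\mu\,y_\alpha H\qquad\text{and}\qquad\mu(y_\alpha y_\beta-2\delta_{\alpha\beta})H.
\end{equation}
Both lie in $\NN$. Their pairings with $-\frac12PH$ are $-2\mu J_0p_\alpha$ and $-4\mu J_0h_{\alpha\beta}$.

\textbf{Step 2: the base point.} Let $0<\iota\le\epsilon$. Maximize $\Psi_{\tilde A}-\iota\sqrt{1+|y|^2}$ over a thin closed tube about $z=0$. There $|\Psi_{\tilde A}-\Psi_A|\le C_R\epsilon$, so the maximum is attained at an interior point with $|z|\le C_R\sqrt\epsilon$. Translate this point to the origin. Then $\tilde A$ is $C_R\sqrt\epsilon$-close to $A$ on $B_R$, and
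\begin{equation}\label{maxpt}
|\N\Psi_{\tilde A}(0)|\le\iota,\qquad\N^2\Psi_{\tilde A}(0)\le\iota.
\end{equation}
Apply Proposition \ref{local} to the family $A_\omega=\gamma^*A^{p,h}$, where $\gamma(x)=V+\varrho Ox$ with $V\in\R^d$ and $O\in SO(n)$. Take $(x_1,t_1)=(\gamma^{-1}(0),\varrho^{-2})$. With Lemma \ref{neck} we obtain
\begin{equation}\label{lower}
\lambda(\tilde A)-\lambda(A)\ge cN^2+\tfrac83\kappa\tr h^3-C(|p|^2+|h|^4).
\end{equation}
Since the left side is nonpositive, $|\omega|+N\le C_R\sqrt\epsilon$.

\textbf{Step 3: the parameters $p$ and $h$.} Let $u_\alpha=O^{-1}\del_{y_\alpha}$. We claim that
\begin{equation}\label{ph}
\begin{split}
|\del_{u_\alpha}\Psi_{\tilde A}(0)+2\mu J_0p_\alpha|&\le\delta(|p|+N),\\
|\del_{u_\alpha}\del_{u_\beta}\Psi_{\tilde A}(0)+4\mu J_0h_{\alpha\beta}|&\le\delta(|p|+|h|+N).
\end{split}
\end{equation}
First consider $\Psi_{A_\omega}$. Because $W$ is radial, its derivatives at $0$ along the $u_\alpha$ do not depend on $O$, so we may take $O=I$. Then $\Psi_{A_\omega}$ is even in $y$ when $p=0$, and independent of $y$ when $p=h=0$, whatever $V$ and $\varrho$ are. Hence its $y$-gradient at $0$ is a linear expression in $p$, and its $y$-Hessian is a linear expression in $(p,h)$, with coefficients continuous in $\omega$. Step 1 gives these coefficients at $\omega=0$, up to $o(1)$ as $R\to\infty$.

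Next replace $A_\omega$ by $A_\omega+B$. The derivatives change by their first variations at $A$, plus an error at most $C_R\sqrt\epsilon\,N$. These first variations are $o(1)N$ as $R\to\infty$, because $B$ is orthogonal on $B_R$ to the forms \eqref{tests}. This proves \eqref{ph}.

By \eqref{maxpt} and \eqref{ph}, we have $|p|\le C(\delta N+\iota)$, and every eigenvalue of $\operatorname{sgn}(\kappa)h$ is at least $-C(\delta|h|+\delta N+\iota)$. For small $\delta$ this gives $\kappa\tr h^3\ge c|h|^3-C(N^3+\iota^3)$. Substituting in \eqref{lower},
\[
\lambda(\tilde A)-\lambda(A)\ge c(N^2+|h|^3)-C(\delta^2N^2+N^3+|h|^4+\iota^2)\ge-C\iota^2.
\]
Letting $\iota\to0$ completes the proof.
\end{proof}

\section{Gastel shrinkers}\label{s5}

\subsection{Separation of variables}
Let $5\le n\le9$ and $m=n-1$. Identify $\fg=\mathfrak{so}(n)$ with $\Lambda^2\R^n$ by $(u\wedge v)\zeta=\ip{v,\zeta}u-\ip{u,\zeta}v$, with the $e_i\wedge e_j$ orthonormal. On $S^m$, let $\nu$ be the position vector, $T$ the tangent bundle and $e_a$ a local orthonormal frame. Define the $\fg$-valued one-form $\theta$ by $\theta_a=e_a\wedge\nu$. The connections
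\[
\N_\psi=d-(1-\psi)\theta\qquad(\psi\in\R)
\]
have curvature $(1-\psi^2)e_a\wedge e_b$. Here $\N_1$ is trivial, and $\N_0$ is the Levi-Civita connection on $\fg=(T\wedge\nu)\oplus\Lambda^2T$.

The Gastel shrinker has no radial component, and on the sphere of radius $r$ it equals $\N_\psi$ with
\[
\psi=1-\frac sa,\qquad s=\frac{r^2}{r^2+\beta},\qquad a=\sqrt{\frac{n-2}8}\in(\tfrac12,1),\qquad\beta=24a-2(n+2)>0.
\]
Its curvature is $O((1+r)^{-2})$. It is nonflat and equivariant, hence not cylindrical. Let a dot denote the derivative in $t=\log r$, and set $w=r^{n-4}e^{-r^2/4}$ and $\mathcal Dv=w^{-1}(w\dot v)^{\displaystyle\cdot}$. Since $\dot s=2s(1-s)$ and $r^2(1-s)=\beta s$,
\begin{equation}\label{Ds}
\mathcal Ds=s\big(2(n-2)-24as+8s^2\big),\qquad\mathcal Ds^2=s^2\big(4n-(48a+16)s+24s^2\big).
\end{equation}
The first identity is the soliton equation $\mathcal D\psi=(m-1)\psi(\psi^2-1)$. Note that $|\psi|<1$ for $r>0$, that $\psi$ has a single zero $t_*$, which is simple, and that
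\begin{equation}\label{psidot}
(m-1)\dot\psi^2=32s^2(1-s)^2\le2.
\end{equation}

In the rest of this section, norms and inner products are those of $L^2(S^m)$. Write a variation as $B=b+\chi\,dt$, where $b(t)$ is a $\fg$-valued one-form on $S^m$. Define
\[
(\KK b)_a=\sum_c[e_a\wedge e_c,b_c],\qquad\Theta b=\sum_a[\theta_a,b_a],\qquad\PP=-\sum_a\operatorname{ad}(\theta_a)^2.
\]
Omitting a positive constant factor, we have
\begin{equation}\label{Qpolar}
\begin{gathered}
Q(B)=\int w\Big(\|\dot b-d_\psi\chi\|^2-2\dot\psi\ip{\chi,\Theta b}+\mathcal H_\psi(b)\Big)dt,\\
\mathcal H_\psi(b)=\|d_\psi b\|^2-(1-\psi^2)\ip{\KK b,b}.
\end{gathered}
\end{equation}
Let $\Delta_\psi=d_\psi^*d_\psi$ on $\fg$-valued functions. It is invertible for $|\psi|<1$, because a parallel section commutes with every $e_a\wedge e_b$ and so vanishes. The Bochner formula \cite{BL} gives
\[
\mathcal H_\psi(b)+\|d_\psi^*b\|^2=\ip{\JJ_\psi b,b},\qquad\JJ_\psi=\N_\psi^*\N_\psi+(m-1)-2(1-\psi^2)\KK.
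\]
All these operators commute with the action of $O(n)$. Let $\mathcal C$ be the Casimir operator of that action.

\begin{lemma}\label{casimir}
With $\Delta_1$ and $\JJ_1$ the Hodge Laplacians of the trivial connection,
\begin{align*}
\Delta_\psi&=\psi\Delta_1+(1-\psi)\big[\mathcal C-2(m-1)+(1-\psi)\PP\big],\\
\JJ_\psi&=\psi\JJ_1+(1-\psi)\big[\mathcal C-2(m-1)+(1-\psi)\PP-2\psi\KK\big].
\end{align*}
On the six $O(m)$-irreducible summands of $T\otimes\fg$, the algebraic operators are the following scalars, where $T_{2,1}$ is the remaining summand of $T\otimes\Lambda^2T$.
\[
\begin{array}{c|ccc|ccc}
&\multicolumn{3}{c|}{T\otimes(T\wedge\nu)}&\multicolumn{3}{c}{T\otimes\Lambda^2T}\\
&\R&\Lambda^2T&S^2_0T&T&\Lambda^3T&T_{2,1}\\\hline
\PP&m-1&m-1&m-1&2&2&2\\
\KK&m-1&1&-1&m-2&2&-1\\
\Theta^*\Theta&0&2&0&m-1&0&0
\end{array}
\]
\end{lemma}
\begin{proof}
Since $\N_\psi=\psi\N_1+(1-\psi)\N_0$, we have
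\[
\N_\psi^*\N_\psi=\psi\N_1^*\N_1+(1-\psi)\N_0^*\N_0-\psi(1-\psi)\PP.
\]
On a homogeneous bundle over the symmetric space $S^m$, one has $\N_0^*\N_0=\mathcal C-\mathcal C_m$, where $\mathcal C_m$ is the Casimir operator of $\mathfrak{so}(m)$ on the fiber. On $\fg$ we have $\mathcal C_m=2(m-1)-\PP$. On $T\otimes\fg$ we have $\mathcal C_m=3(m-1)-\PP-2\KK$. This gives the two formulas.

The values of $\mathcal C_m$ on the six summands are $0$, $2(m-2)$, $2m$, $m-1$, $3(m-3)$ and $3(m-1)$. The rows for $\PP$ and $\KK$ follow. The last row follows from $[\theta_a,\theta_c]=-e_a\wedge e_c$ and from $[\theta_a,\zeta]=-(\zeta e_a)\wedge\nu$ for $\zeta\in\Lambda^2T$.
\end{proof}

As in \cite{GW}, we split variations into isotypic components, here under $O(n)$. By Frobenius reciprocity, an irreducible type $U$ occurs among sections over $S^m$ with multiplicity $\dim\operatorname{Hom}_{O(m)}(U,\text{fiber})$. Sections of type $U$ take values in those summands of the fiber that occur in $U$.

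If the highest weight of $U$ has $\ell_1\ge2$, then $\mathcal C=\sum\ell_i(\ell_i+n-2i)\ge2(m+1)$. Otherwise $U=\Lambda^j\R^n$, on which $\mathcal C=j(n-j)$. This type restricts to $\Lambda^jT\oplus\Lambda^{j-1}T$, so it occurs only for $j\le4$.

Smooth forms with compact support in $\R^n\setminus\{0\}$ are dense in $H^1(G)$. We prove inequalities for such forms and extend them by Fatou's lemma.

\subsection{The nonpositive spectrum}

\begin{prop}\label{high}
$\NN$ has no component of type $U$ unless $U=\R$ or $U=\R^n$.
\end{prop}
\begin{proof}
Let $B$ be of type $U$ and compactly supported in $\R^n\setminus\{0\}$. Subtracting $D(\Delta_\psi^{-1}d_\psi^*b)$ does not change $Q$, and arranges that $d_\psi^*b=0$ on every sphere. Differentiating this condition gives $d_\psi^*\dot b=\dot\psi\,\Theta b$. So the exact part of $\dot b$ is $d_\psi\xi$, where $\xi=\dot\psi\Delta_\psi^{-1}\Theta b$. Discard the coexact part and complete the square in \eqref{Qpolar}:
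\[
Q(B)\ge\int w\Big(\|d_\psi(\chi-2\xi)\|^2+\ip{\JJ_\psi b,b}-3\dot\psi^2\ip{\Theta b,\Delta_\psi^{-1}\Theta b}\Big)dt.
\]
We claim that on each sphere
\begin{equation}\label{sphere}
\ip{\JJ_\psi b,b}-3\dot\psi^2\ip{\Theta b,\Delta_\psi^{-1}\Theta b}\ge\tfrac16\psi^2\|b\|^2.
\end{equation}
Conjugation by $I-2\nu\nu^{\mathsf T}$ exchanges $\N_\psi$ and $\N_{-\psi}$ and preserves types, so we may assume $0\le\psi<1$. Recall that $\JJ_1\ge m$, that $\JJ_1\ge2(m-1)$ on coclosed forms, and that $\Delta_1\ge m$ away from the constants, which have type $\Lambda^2\R^n$. We apply Lemma \ref{casimir}, bounding $\JJ_\psi$ below by a scalar on each summand, and use $4\le m\le8$.

\emph{Case $\ell_1\ge2$.} Here $\Delta_\psi\ge4$. By \eqref{psidot}, $\dot\psi^2\Theta^*\Theta\le2$, so the subtracted term is at most $\frac32\|b\|^2$. On $T\otimes(T\wedge\nu)$ the lower bound for $\JJ_\psi$ is
\[
4+(m-1)(1-\psi)(1-3\psi)\ge4-\tfrac{m-1}3\ge\tfrac53.
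\]
On $T\otimes\Lambda^2T$ it is
\[
m\psi+(1-\psi)\big(6-2(m-1)\psi\big)\ge6-\tfrac{(m+4)^2}{8(m-1)}\ge\tfrac{10}3.
\]

\emph{Case $U=\Lambda^3\R^n$.} Here $\mathcal C-2(m-1)=m-4\ge0$, so $\Delta_\psi\ge4\psi+2(1-\psi)^2\ge2$. Only the summands $\Lambda^2T$ and $\Lambda^3T$ occur. On $\Lambda^2T$ the lower bound for $\JJ_\psi$ is $4\psi+(1-\psi)(3-5\psi)\ge\frac{11}5$, while the subtracted term contributes at most $3\dot\psi^2\le2$. On $\Lambda^3T$ the lower bound is $4\psi+(1-\psi)(2-6\psi)\ge\frac43$, and $\Theta=0$.

\emph{Case $U=\Lambda^4\R^n$.} This type does not occur among $\fg$-valued functions. So $\Theta b=0$, and $b$ is coclosed for $\N_1$ as well, whence $\JJ_1\ge6$. Only $\Lambda^3T$ occurs, and $\mathcal C-2(m-1)=2m-10\ge-2$. Thus $\JJ_\psi\ge6\psi-6\psi(1-\psi)=6\psi^2$.

\emph{Case $U=\Lambda^2\R^n$.} This type has multiplicity two both among functions and among one-forms. Since $d_\psi$ is injective, it is onto, and therefore $b=0$.

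This proves \eqref{sphere}, and so
\[
Q(B)\ge\int w\big(\|d_\psi(\chi-2\xi)\|^2+\tfrac16\psi^2\|b\|^2\big)dt,
\]
where $b$ and $\chi$ refer to the gauge-fixed form. They depend continuously on $B$, from $H^1_{loc}$ to $L^2_{loc}$ away from the origin. So the inequality holds for $B\in\NN$ of type $U$. There $Q(B)\le0$, which forces $b=0$ and $\chi=0$. Hence $B$ is pure gauge on $\R^n\setminus\{0\}$, and $B=0$ by \eqref{nogauge}.
\end{proof}

For the type $\R^n$ we use the profile $\psi$ itself as a comparison function. A similar device counts sphaleron instabilities in Einstein-Yang-Mills theory \cite{VBLS}.

\begin{prop}\label{vector}
The type $\R^n$ has multiplicity at most one in $\NN$.
\end{prop}
\begin{proof}
Let $f$ be a linear function on $S^m$ with $\|\N f\|=1$, so that $\N^2f=-fg_{S^m}$ and $m\|f\|^2=1$. The sections
\[
\phi_0=\N f\wedge\nu,\qquad\phi_1=-f\theta,\qquad(\phi_2)_a=-(m-1)^{-1/2}e_a\wedge\N f
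\]
have unit norm and generate the type $\R^n$. So it suffices to consider $B=u\phi_1+q\phi_2+\chi\phi_0\,dt$, with $u,q,\chi$ functions of $t$. Put $Y=\sqrt{m-1}\,\psi$. Then
\[
d_\psi\phi_0=\phi_1+Y\phi_2,\qquad\ip{\phi_0,\Theta\phi_2}=-\sqrt{m-1},\qquad\mathcal DY=(Y^2+1-m)Y.
\]
For $b_a=e_a\wedge\N f$ one finds $(d_\psi b)_{ac}=2f\,e_a\wedge e_c-\psi(f_ae_c-f_ce_a)\wedge\nu$. Hence $\|d_\psi\phi_2\|^2=2+\psi^2$ and $\mathcal H_\psi(\phi_2)=Y^2+4-m$.

Subtract $D(u\phi_0)$ to make $u=0$. This does not change $q(t_*)$, since $Y(t_*)=0$. Now \eqref{Qpolar} reads
\[
Q(B)=\int w\Big(\chi^2+(\dot q-Y\chi)^2+2\dot Y\chi q+(Y^2+4-m)q^2\Big)dt.
\]
Suppose $q(t_*)=0$, and write $q=Yv$ with $v$ smooth. The equation for $Y$ gives $\int w(\dot q^2+(Y^2+1-m)q^2)=\int wY^2\dot v^2$. Also $Y\dot q-\dot Yq=Y^2\dot v$. Therefore
\[
Q(B)=\int w\big(\chi^2+3q^2+Y^2(\dot v-\chi)^2\big)dt\ge\int w(\chi^2+3q^2)\,dt.
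\]
The condition $q(t_*)=0$ defines a closed hyperplane in which the test forms are dense, so the inequality extends to that hyperplane. By \eqref{nogauge}, the hyperplane meets $\NN$ only in $0$.
\end{proof}

The last type is the equivariant one, already treated in \cite{DS,GS}. We give a short direct argument.

\begin{prop}\label{scalar}
The trivial type has multiplicity at most one in $\NN$.
\end{prop}
\begin{proof}
Here $B=v(t)\theta$, and $Q(B)$ is a positive multiple of $\int w\,v\,L_0v\,dt$, where
\[
L_0=-\mathcal D+(m-1)(3\psi^2-1)=-\mathcal D+2(n-2)-48as+24s^2.
\]
By \eqref{Ds}, $L_0s=s^2(16s-24a)$ and $L_0s^2=s^2(16s-2n-4)$. The polynomial $16c(1-c)+24ac-2(n+2)$ is negative at $c=0$ and equals $\beta>0$ at $c=1$. Let $c\in(0,1)$ be a root. Then $v_1=s(s-c)$ satisfies $L_0v_1=16(1-c)s\,v_1$. If $v$ vanishes where $s=c$, then
\[
\int w\,v\,L_0v\,dt=\int w\Big(v_1^2\big(\del_t(v/v_1)\big)^2+16(1-c)s\,v^2\Big)dt\ge16(1-c)\int w\,s\,v^2dt.
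\]
So once more a hyperplane meets $\NN$ only in $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gastel}]
By Propositions \ref{high}--\ref{scalar}, $\dim\NN\le n+1$. The eigenforms $H$ and $V\hook F$ already span a space of this dimension. Finally, $|H|^2$ is a positive multiple of $r^2(r^2+\beta)^{-4}$, so $r\del_r|H|^2=(2-8s)|H|^2$. Integrating by parts in \eqref{kappa},
\[
\kappa=\int\big(3|H|^2+\tfrac12r\del_r|H|^2\big)G=4\int(1-s)|H|^2G>0.\qedhere
\]
\end{proof}

\begin{rmk}\label{group}
Regarded as an $SO(n+1)$-connection, the Gastel shrinker is $\FF$-unstable. The form $b=d\nu\wedge e_{n+1}$ satisfies $d_\psi b=0$ and $\KK b=(m-1)b$, so $Q(b)=-(m-1)\|b\|^2\int w(1-\psi^2)\,dt<0$. It lies in $H^1(G)$ because $n\ge5$, and it is pointwise orthogonal to $H$ and $V\hook F$.
\end{rmk}

\section{Generic singularities}\label{s6}

Let $(M^n,g)$ be closed. For a connection $\cA$ over $M$, a point $q$ with an orthonormal frame, and $r>0$, let $\cA^{q,r}$ be the pullback of $\cA$ by $x\mapsto\exp_q(rx)$.

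We use three standard facts about the flow; see \cite{Weinkove}. It exists as long as the curvature is bounded, and
\begin{equation}\label{bochner}
\del_t|F|\le\Delta|F|+C_0|F|^2+C_M|F|,
\end{equation}
where $C_0$ depends only on $n$ and $\fg$. A curvature bound on a short time interval gives $|\N^lF|\le C_lt^{-l/2}$. Finally, rescaled flows with uniformly bounded curvature subconverge modulo gauge, smoothly on compact sets at positive times.

We also need a version of Hamilton's formula with a small error.

\begin{lemma}\label{mono}
For $q\in M$, let $\rho_q$ be a smooth function equal to $d(q,\cdot)^2$ near $q$ and positive elsewhere, chosen uniformly in $q$. For $0<T'-t\le1$ put
\[
\Gamma=(4\pi(T'-t))^{-\frac n2}e^{-\frac{\rho_q}{4(T'-t)}},\qquad\FF^M_{q,T'}(t)=(T'-t)^2\int_M|F|^2\Gamma.
\]
Then along the flow $\frac d{dt}\FF^M_{q,T'}\le C(M)(T'-t)^2\sup_M|F|^2$.
\end{lemma}
\begin{proof}
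For any positive $\Gamma$, Hamilton's computation \cite{Hamilton} gives
\[
\frac d{dt}\int|F|^2\Gamma\le\int|F|^2(\del_t+\Delta)\Gamma-2\int(\N_i\N_j\log\Gamma)\ip{e_i\hook F,e_j\hook F}\Gamma.
\]
Let $\varsigma=\rho_q/(T'-t)$. Both $\Gamma^{-1}(\del_t+\Delta)\Gamma$ and $\N^2\log\Gamma+\frac g{2(T'-t)}$ are $O(\varsigma+\varsigma^2)$, and $\int(\varsigma+\varsigma^2)\Gamma\le C$. The term in $g$ cancels the derivative of $(T'-t)^2$.
\end{proof}

\begin{prop}\label{dynamic}
Let $A$ be as in Proposition \ref{rigid}, with $|F_A|\to0$ at infinity. Let $\cA_i$ be connections over $M$, and let $\ell_i\to0$. Suppose that $\cA_i^{q,\ell_i}\to A$ in $C^1_{loc}$ modulo gauge, and that
\[
\lim_{\Lambda\to\infty}\limsup_{i\to\infty}\sup_{M\setminus B(q,\Lambda\ell_i)}\ell_i^2|F_{\cA_i}|=0.
\]
Then for large $i$ the flow $\cA(t)$ starting at $\cA_i$ has a type I singularity at a finite time $T$. At some point $q_\infty$, the rescalings $\cA(t)^{q_\infty,\sqrt{T-t}}$ converge to $A$ in $C^\infty_{loc}$ as $t\to T$, modulo gauge and rotation.
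\end{prop}
\begin{proof}
Take $K,R,\epsilon_1$ from Proposition \ref{rigid}, and let $\dist(\tilde A,A)$ be the infimum over all gauges of $\sup_{B_R}|\tilde A-A|$. Fix $\delta\in(0,1)$ with $C_0\delta\le\frac14$, and $R_1$ with $|F_A|<\delta/2$ outside $B_{R_1/2}$. We next fix a small $\tau>0$, and then $\epsilon_0\ll\tau\epsilon_1$. Call $(t,q',r)$ \emph{good} if, for some frame at $q'$,
\[
\dist(\cA(t)^{q',r},A)<\epsilon_0,\qquad r^2|F|<K\ \text{on }M,\qquad r^2|F|<\delta\ \text{off }B(q',R_1r).
\]
For large $i$, the triple $(t_0,q_0,r_0)=(0,q,\ell_i)$ is good. After a good time $t$ with $r$ small, \eqref{bochner} shows that $r^2|F|\le2K$ on $[t,t+\tau r^2]$. Integrating the bound on $D^*F$ then gives
\begin{equation}\label{drift}
\dist(\cA(t+sr^2)^{q',r},A)\le\epsilon_0+C\sqrt s<\epsilon_1\qquad(0\le s\le\tau).
\end{equation}

\textbf{Step 1: good times persist.} We claim that for large $i$ there is an infinite sequence of good triples with
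\begin{equation}\label{iterate}
t_{j+1}=t_j+\tau r_j^2,\qquad\Big|\frac{r_{j+1}^2}{r_j^2}-(1-\tau)\Big|\le C_1\epsilon_0,\qquad d(q_j,q_{j+1})\le C_1\epsilon_0r_j.
\end{equation}
Here $C_1$ is a fixed large multiple of the constant $C$ in Proposition \ref{rigid}, and we take $C_1\epsilon_0\le\tau/2$.

Suppose that for infinitely many $i$ the sequence cannot be continued past $j=j(i)$. Rescale at $(t_j,q_j,r_j)$ and pass to a limit flow $A(s)$ on $\R^n\times(0,\tau]$, which has $|F|\le2K$.

Let $T'\le t_j+2r_j^2$. For $l\le j$ and $t\in[t_l,t_l+\tau r_l^2]$, \eqref{iterate} gives $T'-t\le4r_l^2$, so $(T'-t)|F|\le8K$. By Lemma \ref{mono}, any $\FF^M_{q',T'}$ exceeds its initial value by at most $C\ell_i^2$ at these times. Since $T'\le4\ell_i^2$, the hypotheses on $\cA_i$ bound that initial value by $\lambda(A)+o(1)$, uniformly in $q'$ and $T'$. So every $A(s)$ satisfies condition (a) of Proposition \ref{rigid}.

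By \eqref{drift} and that proposition, $A(s)$ is a similar copy of $A$, with some center $(x(s),\varrho(s))$. As $s\to0$ this center lies within $C\epsilon_0+o(1)$ of $(0,1)$. Monotonicity on $\R^n$ gives
\[
\lambda(A)=\FF_{x(\tau),\varrho(\tau)}(A(\tau))\le\FF_{x(\tau),\varrho(\tau)+\tau-s}(A(s)).
\]
The maximum in Lemma \ref{basepoint} is unique, so $x(s)=x(\tau)$ and $\varrho(s)=\varrho(\tau)+\tau-s$. Put $q_{j+1}=\exp_{q_j}(r_jx(\tau))$ and $r_{j+1}^2=\varrho(\tau)r_j^2$. Then \eqref{iterate} holds, and in a suitable frame $\cA(t_{j+1})^{q_{j+1},r_{j+1}}\to A$ smoothly on compact sets, modulo gauge.

So the new triple can fail to be good only through a curvature bound, and only at points whose distance from $q_j$, divided by $r_j$, tends to infinity. Take a limit flow based at such points. Comparing \eqref{bochner} with the linear heat equation shows that this limit has $|F|\le e^{2C_0Ks}\delta$ at time $s$. The maximum principle, started at times $s\to0$, then gives $|F|\le\delta/(1-C_0\delta\tau)$ at time $\tau$. As $\varrho(\tau)\le1-\tau/2$, we get $\varrho(\tau)|F|<\delta$. Hence the new triple is good for large $i$, a contradiction.

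\textbf{Step 2: the blowup limit.} Fix a large $i$. By \eqref{iterate}, $t_j\to T<\infty$ and $q_j\to q_\infty$, with
\[
T-t_j=r_j^2\big(1+O(\epsilon_0/\tau)\big),\qquad d(q_j,q_\infty)=O(\epsilon_0/\tau)\,r_j.
\]
In particular $|F|\le C/(T-t)$. By Lemma \ref{mono}, $\FF^M_{q_\infty,T}(t)$ has a limit as $t\to T$.

Consider any subsequential limit of the flows rescaled at $(t_j,q_j,r_j)$. The corresponding $\FF$-functional is constant along it, so by the monotonicity formula it is self-similar. Its slice at time $0$ is a soliton centered within $\epsilon_1$ of $(0,1)$, with $|F|\le K$ and at distance at most $\epsilon_0$ from $A$. By Proposition \ref{rigid}(b), this slice is a similar copy of $A$. Every sequence of times tending to $T$ lies in the intervals $[t_j,t_{j+1}]$, so the convergence follows. Since $A$ is not flat, $T$ is a singular time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
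By Theorem \ref{gastel}, Proposition \ref{dynamic} applies to the Gastel shrinker $A$. Trivialize the bundle over a small ball about a point $q$. With a fixed cutoff function, glue the rescaling of $A$ to scale $\ell_i\to0$ into a fixed connection. Since $|A|\le C(1+|x|)^{-1}$ and $|\del A|\le C(1+|x|)^{-2}$, the resulting connections $\cA_i$ have $|F|\le C(\ell_i+d(q,\cdot))^{-2}$. So they satisfy the hypotheses of Proposition \ref{dynamic}, and so does any sequence $\cA_i'$ with $\|\cA_i'-\cA_i\|_{C^1}\to0$. If every $\cA_i$ were a $C^1$ limit of connections for which the conclusion fails, a diagonal sequence would contradict that proposition.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BL} J.-P. Bourguignon and H. B. Lawson, \emph{Stability and isolation phenomena for Yang-Mills fields}, Comm. Math. Phys. 79 (1981).
\bibitem{CZ} Z. Chen and Y. Zhang, \emph{Stabilities of homothetically shrinking Yang-Mills solitons}, Trans. Amer. Math. Soc. 367 (2015); arXiv:1410.5150.
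\bibitem{CIM} T. H. Colding, T. Ilmanen and W. P. Minicozzi II, \emph{Rigidity of generic singularities of mean curvature flow}, Publ. Math. IH\'ES 121 (2015).
\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012).
\bibitem{DS} R. Donninger and B. Sch\"orkhuber, \emph{Stable blowup for the supercritical Yang-Mills heat flow}, J. Differential Geom. 113 (2019).
\bibitem{Gastel} A. Gastel, \emph{Singularities of first kind in the harmonic map and Yang-Mills heat flows}, Math. Z. 242 (2002).
\bibitem{GS} I. Glogi\'c and B. Sch\"orkhuber, \emph{Nonlinear stability of homothetically shrinking Yang-Mills solitons in the equivariant case}, Comm. Partial Differential Equations 45 (2020).
\bibitem{GW} J. E. Greilhuber and D. Wallauch, \emph{On the mode stability of a self-similar blow-up of Yang-Mills heat flow in five dimensions}, arXiv:2611.28320.
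\bibitem{Hamilton} R. S. Hamilton, \emph{Monotonicity formulas for parabolic flows on manifolds}, Comm. Anal. Geom. 1 (1993).
\bibitem{KS} C. Kelleher and J. Streets, \emph{Entropy, stability, and Yang-Mills flow}, Commun. Contemp. Math. 18 (2016); arXiv:1410.4547.
\bibitem{KO} D. Kim and T. Ozuch, \emph{Blowdowns along Ricci flow in dimension four}, arXiv:2611.00139.
\bibitem{KL} J. Kim and S. Lee, \emph{Type-I blowup solutions for Yang-Mills flow}, arXiv:2411.19293.
\bibitem{MRS} F. Merle, P. Rapha\"el and J. Szeftel, \emph{On strongly anisotropic type I blowup}, Int. Math. Res. Not. (2020).
\bibitem{Naito} H. Naito, \emph{Finite time blowing-up for the Yang-Mills gradient flow in higher dimensions}, Hokkaido Math. J. 23 (1994).
\bibitem{Rade} J. R\aa de, \emph{On the Yang-Mills heat equation in two and three dimensions}, J. Reine Angew. Math. 431 (1992).
\bibitem{VBLS} M. S. Volkov, O. Brodbeck, G. Lavrelashvili and N. Straumann, \emph{The number of sphaleron instabilities of the Bartnik-McKinnon solitons and non-Abelian black holes}, Phys. Lett. B 349 (1995).
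\bibitem{Waldron} A. Waldron, \emph{Long-time existence for Yang-Mills flow}, Invent. Math. 217 (2019).
\bibitem{Weinkove} B. Weinkove, \emph{Singularity formation in the Yang-Mills flow}, Calc. Var. Partial Differential Equations 19 (2004).
\end{thebibliography}

\end{document}
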